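\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
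\DeclareMathOperator{\Res}{Res}

\title[Torelli theorems for the homological monodromy]{Torelli theorems for the homological monodromy of tame polynomials and Lefschetz pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex projective manifold of any dimension, together with a Lefschetz pencil of large degree, is determined by the critical values and the homological monodromy of the pencil. The same holds for semi-quasi-homogeneous Morse polynomials in any number of variables. As applications, a general polynomial is determined by the volumes of its sublevel sets near one minimum and, in large characteristic, by the number of points on its fibers.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $f$ be a tame polynomial on $\C^n$, or a Lefschetz pencil on a projective manifold of dimension $n$, and let $\Sigma$ be its set of critical values. The fundamental group of the complement of $\Sigma$ acts on the vanishing homology of a regular fiber. This action is the homological monodromy of $f$. For Morse functions it is encoded by one integer matrix, the intersection matrix of the vanishing cycles (see \cite{AGV,Bro,DN,NN,Voi}). M.~Escario~\cite{Es} gave an algorithm which computes it for tame polynomials in two variables, and used it to separate two Galois conjugate polynomials. The question behind such computations is how much of $f$ this linear invariant retains. For $n=1$, Riemann's existence theorem recovers a branched covering from its critical values and its permutation monodromy. We ask whether, in higher dimension, the critical values and the homological monodromy still determine $f$.

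The answer is known to be affirmative for the morsifications of two classes of singularities: the simple ones, by work of E.~Looijenga~\cite{Lo} and P.~Deligne (see~\cite{HR}), and the simple elliptic ones, by work of C.~Hertling and C.~Roucairol~\cite{HR}. These proofs use that the map which sends a morsification to its critical values is a covering. In general, Deligne~\cite{De87} showed that an irreducible monodromy determines the Hodge structures of the fibers. If the fibers are curves, one can continue with the classical Torelli theorem. For hypersurface sections of large degree and higher dimension, the theorems of R.~Donagi~\cite{Do} and M.~Green~\cite{Gr} concern generic members only, and give no conclusion about a given pencil. Known results for individual families are rigidity theorems, which exclude deformations (C.~Peters~\cite{Pe}, E.~Viehweg and K.~Zuo~\cite{VZ} and, for certain Lefschetz pencils, Y.~Zhang~\cite{Zh} and A.~Javanpeykar~\cite{Ja}), and finiteness theorems (P.~Engel, A.~Lin and S.~Tayou~\cite{ELT}).

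We prove uniqueness, in every dimension and on every projective manifold (Theorem~\ref{t:pencil} and Proposition~\ref{p:bound}):

\smallskip
\emph{Let $X\subset\PP^r$ be smooth of dimension $n\ge2$, and let $f$ be a Lefschetz pencil of hypersurface sections of degree at least $\max(n+2,\,9\deg X)$. If a Lefschetz pencil $f'$ of degree at least $n+2$ on a projective manifold $X'$ of dimension $n$ has the same critical values and the same homological monodromy as $f$, then $(X',f')$ is isomorphic to $(X,f)$.}
\smallskip

For $X=\PP^n$ every degree $d\geq n+2$ is allowed. For polynomials the degree need not be large (Theorem~\ref{t:poly}):

\smallskip
\emph{Two semi-quasi-homogeneous Morse polynomials on $\C^n$ with the same critical values and the same homological monodromy differ by an automorphism of $\C^n$.}
\smallskip

Both statements use only the monodromy with complex coefficients, and neither has a genericity assumption beyond the Lefschetz or Morse condition.

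The method is as follows. We do not try to recover a fiber from its Hodge structure. We recover instead the finite set $Z$ of critical points. The periods of a form $\omega/df$ make up a section of the cohomology bundle, and the sections which arise in this way can be recognized from the monodromy alone. The period over the cycle which vanishes at $p\in Z$ has leading coefficient proportional to $\omega(p)$. Hence the monodromy determines a space $W$ of $n$-forms together with the configuration $Z\subset\PP(W^*)$. We then show that this configuration determines the manifold and the function. For pencils, the point is that almost all quadrics through $Z$ contain $X$, and this forces the $2\times2$ minors which define $X'$ to vanish on $X$.

Section~\ref{s:cycles} fixes notation and recalls classical facts. Section~\ref{s:critical} studies the equations satisfied by $Z$. The main theorems are stated in Section~\ref{s:main}. In Section~\ref{s:appl} we apply them to real polynomials and to polynomials over finite fields. Their proofs occupy Section~\ref{s:proof}.

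\section{Vanishing cycles, monodromy and periods}\label{s:cycles}

Throughout, $n\ge2$ and homology has complex coefficients unless otherwise stated. Estimates for multivalued functions are understood on every sector of bounded opening. Two local systems on punctured lines are compared on their common domain. General references for this section are \cite{AGV} and \cite{Voi}.

\subsection{A nondegenerate critical point.}
Let $p_i$ be a nondegenerate critical point of $f$, the only one with value $t_i$, and let $\delta_i$ be its vanishing cycle. The local monodromy is given by the Picard--Lefschetz formula
\begin{equation}\label{e:PL}
h_i(\gamma)=\gamma+\epsilon\langle\gamma,\delta_i\rangle\delta_i ,
\end{equation}
where the sign $\epsilon$ depends only on $n$. It has determinant $(-1)^n$. For a holomorphic $n$-form $\omega$ and a flat family $\gamma$ of $(n-1)$-cycles in the fibers we write
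$$I_\omega(\gamma,t):=\int_{\gamma(t)}\omega/df .$$
If $f=t_i+\sum z_k^2$ and $\omega=u\,dz_1\wedge\dots\wedge dz_n$ near $p_i$, then
\begin{equation}\label{e:lead}
I_\omega(\delta_i,t)=c\,(t-t_i)^{n/2-1}\bigl(u(p_i)+O(|t-t_i|)\bigr),
\end{equation}
with $c\neq0$ independent of $\omega$.

\subsection{Semi-quasi-homogeneous polynomials.}
Fix rational weights $0<w_k\le1/2$ for the variables $x_1,\dots,x_n$ and put $|w|:=\sum w_k$. The weight $\wt P$ of a polynomial is the largest weight of its monomials. We put $dx:=dx_1\wedge\dots\wedge dx_n$ and $\wt(P\,dx):=\wt P+|w|$.

\begin{definition}\label{d:sqh}
A polynomial $f$ is \emph{semi-quasi-homogeneous} if, for some such weights, $\wt f=1$ and the part $f_0$ of weight $1$ has an isolated critical point at the origin. We denote by $\mu$ the Milnor number of $f_0$. We call $f$ \emph{Morse} if its critical points are nondegenerate and have pairwise distinct values.
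\end{definition}

Let $f$ have both properties. It has $\mu$ critical points $p_1,\dots,p_\mu$ (see Lemma~\ref{l:basis}), with values $\Sigma_f=\{t_1,\dots,t_\mu\}$. Its gradient is a proper map, so $f$ is tame. By \cite{Bro,DN}, $f$ is a fibration over $\C\setminus\Sigma_f$, and over a small disk around $t_i$ it is trivial outside a Milnor ball at $p_i$. We denote by $\cH_f$ the local system with stalks $H_{n-1}(f^{-1}(t))$. The vanishing cycles $\delta_1,\dots,\delta_\mu$ attached to a geometric basis of $\pi_1(\C\setminus\Sigma_f)$ form a basis of its stalk.

\begin{lemma}\label{l:log}
For every polynomial $n$-form $\omega$ and every $\gamma$ we have $I_\omega(\gamma,t)=O\bigl(\bigl|\log|t-t_i|\bigr|\bigr)$ as $t\to t_i$.
\end{lemma}
\begin{proof}
The part of $\gamma(t)$ outside the Milnor ball gives a bounded contribution. After a rotation of the Morse coordinates, $\tau:=t-t_i$ is positive. The homology of the Milnor fiber relative to its boundary is generated by the disk $z=\bigl((\tau+|v|^2)^{1/2},\sqrt{-1}\,v\bigr)$, with $v$ in a ball of $\R^{n-1}$. The integral over this disk is bounded by a multiple of $\int(\tau+|v|^2)^{-1/2}dv=O(|\log\tau|)$.
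\end{proof}

\subsection{Lefschetz pencils.}\label{ss:pencils}
Let $X\subset\PP^r$ be smooth and connected of dimension $n$, with canonical bundle $K$.

\begin{definition}
A \emph{Lefschetz pencil of degree $d$} is a rational function $f=s_1/s_0$, with $s_0,s_1\in H^0(X,\cO(d))$, such that the divisors of $s_0$ and $s_1$ are smooth and transversal along their intersection, and each singular member $X_t:=\{s_1=ts_0\}$, $t\in\PP^1$, has exactly one singular point, which is an ordinary double point.
\end{definition}

We denote these singular points by $p_i$, and by $\Sigma_f=\{t_i\}\subset\PP^1$ their values. The homological monodromy of $f$ is the local system $\cV_f$ on $\PP^1\setminus\Sigma_f$ with stalks
$$\ker\bigl(H^{n-1}(X_t)\to H^{n+1}(X)\bigr).$$
We identify cycles with their Poincar\'e duals. By Lefschetz theory \cite[Chapters 2 and 3]{Voi}, \cite[\S5]{W1}, the stalk is spanned by the vanishing cycles, these are conjugate up to sign under the monodromy, and the intersection form is nondegenerate on it. In particular, if $\cV_f\ne0$, then $\cV_f$ is irreducible over $\C$ and the image of $h_i-1$ is the nonzero line $\C\delta_i$.

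\section{Properties of the critical set}\label{s:critical}

\subsection{The critical set of a polynomial.}
In this subsection any number $n\geq1$ of variables is allowed.

\begin{lemma}\label{l:basis}
Let $f$ be semi-quasi-homogeneous and let $J$ be the ideal of its partial derivatives. Then $\dim\C[x]/J=\mu$, and every nonzero element of $J^m$ has weight at least $m\cdot\min_k(1-w_k)$.
\end{lemma}
\begin{proof}
Let $x^{a_1},\dots,x^{a_\mu}$ be a monomial basis of the Milnor algebra of $f_0$. The $\partial_kf_0$ form a homogeneous regular sequence, so these monomials are a basis of $\C[x]$ as a module over $\C[\partial_1f_0,\dots,\partial_nf_0]$. Hence the top weight parts of the products $x^{a_j}\prod_k(\partial_kf)^{b_k}$ form a basis of $\C[x]$. By induction on the weight, so do the products themselves, and the weight of a linear combination is the largest weight of the products which occur in it. The ideal $J^m$ is spanned by the products with $\sum b_k\ge m$.
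\end{proof}

\begin{corollary}\label{c:vanish}
Assume moreover that $f$ is Morse and that all $w_k<1/2$. Let $Z$ be its critical set.
\begin{enumerate}[(a)]
\item A polynomial of weight at most $1/2$ which vanishes on $Z$ is zero.
\item A polynomial of weight at most $1$ which vanishes on $Z$ together with its differential is zero.
\end{enumerate}
\end{corollary}
\begin{proof}
The ideal $J$ is the product of the maximal ideals of the points of $Z$. So the polynomial lies in $J$ in case (a) and in $J^2$ in case (b).
\end{proof}

\begin{lemma}\label{l:split}
Let $f$ be semi-quasi-homogeneous with $\mu\ge2$. After a polynomial automorphism which preserves weights,
$$f=f_1(x_1,\dots,x_m)+x_{m+1}^2+\dots+x_n^2,$$
where $m\ge1$ and $f_1$ is semi-quasi-homogeneous with weights $w_1,\dots,w_m<1/2$.
\end{lemma}
\begin{proof}
Call $y$ the variables of weight $1/2$ and $x$ the others. Then $f=Q(y)+\sum y_kl_k(x)+r(x)$, with $Q$ a quadratic form and $\wt l_k\le1/2$. The part of weight $1/2$ of $l_k$ has no linear term. So every point $(0,y)$ with $y\in\ker Q$ is critical for $f_0$, and $Q$ is nondegenerate. Now complete the squares. If $m=0$ then $\mu=1$.
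\end{proof}

\subsection{The adjoint embedding.}
The next lemma is a form of the determinantal presentation of sufficiently ample embeddings, see \cite{EKS,SS}.

\begin{lemma}\label{l:adjoint}
Let $X$ be as in Section~\ref{ss:pencils} and $d\ge n+2$. Put
$$A:=H^0(X,\cO(1)),\qquad B:=H^0(X,K(d-1)),\qquad W:=H^0(X,K(d)).$$
\begin{enumerate}[(a)]
\item The bundle $K(d)$ is very ample, and $\dim W\le(n+1)\dim B$.
\item A point $[\lambda]\in\PP(W^*)$ lies on $X$ if and only if the bilinear form $\lambda(ab)$ on $A\times B$ has rank at most $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Kodaira vanishing, $H^i(K(d-1-i))=0$ for $i>0$. So $K(d-1)$ is $0$-regular \cite[\S1.8]{La}. In particular it is globally generated, and $K(d)$ is very ample. Its direct image under a finite linear projection $X\to\PP^n$ is $0$-regular too, so $H^0(\PP^n,\cO(1))\otimes B\to W$ is onto. This proves (a).

In (b) the condition is clearly necessary. Conversely, let $\lambda(ab)=\alpha(a)\beta(b)$. Since $A\otimes B\to W$ is onto, $\alpha$ and $\beta$ are nonzero. Regard $K(d-1)$ as a sheaf on $\PP(A^*)$ and let $\mathcal N$ be the kernel of $B\otimes\cO\to K(d-1)$ there. The cohomology sequence shows that $\mathcal N$ is $1$-regular. So $\mathcal N(1)$ is generated by its sections, which are the tensors $\sum a_k\otimes b_k$ with $\sum a_kb_k=0$. Therefore the fiber of $K(d-1)$ at $[\alpha]$ is the quotient of $B$ by the corresponding elements $\sum\alpha(a_k)b_k$. The form $\beta$ vanishes on them, because $\sum\alpha(a_k)\beta(b_k)=\lambda(\sum a_kb_k)$. Hence this fiber is nonzero, so $[\alpha]\in X$ and $\beta$ is the evaluation at $[\alpha]$ up to a scalar. The same then holds for $\lambda$.
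\end{proof}

\subsection{The critical set of a pencil.}
Let $f=s_1/s_0$ be a Lefschetz pencil of degree $d$ on $X$, and let $\cI_Z$ be the ideal sheaf of $Z=\{p_i\}$. We regard sections of $\cO(k)$ as homogeneous functions on the affine cone over $X$ minus its vertex. Let $\cD$ be the bundle on $X$ of $\C^*$-invariant vector fields on this cone. It is an extension
$$0\to\cO\to\cD\to T_X\to0,$$
where $\cO$ is spanned by the Euler field. Differentiating $n+1$ general linear forms gives injections of sheaves
\begin{equation}\label{e:incl}
\cD\hookrightarrow\cO(1)^{\oplus(n+1)},\qquad \Lambda^2\cD\hookrightarrow\cO(2)^{\oplus n(n+1)/2}.
\end{equation}

\begin{lemma}\label{l:EN}
Let $M$ be a line bundle such that $K(3d)\otimes M^{-1}$ is ample. Then every section of $\cI_Z\otimes M$ has the form $\xi(ds_0,ds_1)$ with $\xi\in H^0(\Lambda^2\cD\otimes M(-2d))$.
\end{lemma}
\begin{proof}
Consider the map $(ds_0,ds_1):\cD(-d)\to\cO^2$. It has rank $2$ along the base locus. Where $s_0\ne0$, the derivative of $s_0$ along the Euler field is a unit, so the $2\times2$ minors generate the ideal of the partial derivatives of $f$. Where $s_1\neq0$ the same holds with $1/f$. Thus the minors generate $\cI_Z$. As $Z$ has the expected codimension $n$, the Eagon--Northcott complex \cite[Appendix B.2]{La}
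$$0\to E_{n+1}\to\dots\to E_2\to\cI_Z\to0,\qquad E_j:=(\Lambda^j\cD)(-jd)^{\oplus(j-1)},$$
is exact. It suffices to show that $H^{j-2}(E_j\otimes M)=0$ for $j\ge3$. The bundle $\Lambda^j\cD$ is an extension of the bundles $\Lambda^iT_X=\Omega^{n-i}\otimes K^{-1}$ with $i=j-1,j$. So we need
$$H^{j-2}\bigl(\Omega^{n-i}\otimes(K(jd)\otimes M^{-1})^{-1}\bigr)=0 .$$
This is the Akizuki--Nakano theorem \cite[\S4.2]{La}, since $K(jd)\otimes M^{-1}$ is ample and $(j-2)+(n-i)<n$.
\end{proof}

\begin{proposition}\label{p:Z}
Assume that $d\ge n+2$ and that $K^{-1}(d)$ is ample.
\begin{enumerate}[(a)]
\item $2\,h^0\bigl(\cI_Z\otimes K^2(2d)\bigr)\le n(n+1)\,h^0(K^2(2))$.
\item A section of $\cO(2d)$ which vanishes to order two at every point of $Z$ is zero.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) follows from Lemma~\ref{l:EN} with $M=K^2(2d)$ and from \eqref{e:incl}.

Since $K(d)$ is ample, the lemma also applies to $M=\cO(d+1)$ and to $M=\cO(2d)$. As $d\ge4$, \eqref{e:incl} shows that $(\Lambda^2\cD)(1-d)$ has no sections. Therefore
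\begin{equation}\label{e:low}
H^0(\cI_Z(d+1))=0 .
\end{equation}
Let $D$ be a section as in (b). Choose the basis of the pencil so that $s_0$ vanishes at no point of $Z$. Write $D=\xi(ds_0,ds_1)$ with $\xi\in H^0(\Lambda^2\cD)$, and put $\theta:=\xi(ds_0,\cdot)\in H^0(\cD(d))$. Then $\theta s_0=0$ and $D=\theta s_1=s_0\,\theta f$. Let $p\in Z$. Since $\theta f$ vanishes to order two at $p$ and the Hessian of $f$ is nondegenerate, the image of $\theta$ in $T_X(d)$ vanishes at $p$. So $\theta(p)$ is a multiple of the Euler field, and $\theta s_0=0$ forces $\theta(p)=0$. By \eqref{e:incl} and \eqref{e:low}, $\theta=0$. Hence $D=0$.
\end{proof}

\section{Torelli theorems}\label{s:main}

\subsection{Torelli theorem for polynomials.}
We use the following hypothesis.

\begin{hypothesis}\label{h:poly}
The polynomial is semi-quasi-homogeneous and Morse, and $\mu\ge2$.
\end{hypothesis}

If $\mu=1$, the polynomial is $t_1+\sum x_k^2$ in suitable coordinates, so nothing is lost by excluding this case. The next proposition expresses the connectedness of the Dynkin diagram, which is due to A.~Gabri\'elov, F.~Lazzeri and L\^e D.~T. (see \cite[\S2.5]{HR}). We include a short proof in Section~\ref{s:proof}.

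\begin{proposition}\label{p:irr}
Let $f$ satisfy Hypothesis~\ref{h:poly}. Every proper local subsystem of $\cH_f$ lies in the radical of the intersection form, and no vanishing cycle does. Hence each vanishing cycle generates $\cH_f$, and the quotient $\overline\cH_f$ by the radical is the only irreducible quotient of $\cH_f$.
\end{proposition}

\begin{definition}\label{d:general}
A polynomial of degree $d\ge3$ in $n$ variables, over a field in which $2d\neq0$, is \emph{general} if its leading form defines a smooth hypersurface of $\PP^{n-1}$ and it has $(d-1)^n$ distinct critical values over the algebraic closure.
\end{definition}

General complex polynomials satisfy Hypothesis~\ref{h:poly} with all weights $1/d$.

\begin{theorem}\label{t:poly}
Let $f,g:\C^n\to\C$ satisfy Hypothesis~\ref{h:poly}, possibly for different weights. The following are equivalent:
\begin{enumerate}
\item $f=g\circ\varphi$ for a polynomial automorphism $\varphi$ of $\C^n$.
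\item $\Sigma_f=\Sigma_g$ and, for a common geometric basis and suitable orientations, the vanishing cycles of $f$ and $g$ have the same intersection matrix.
\item $\cH_f\cong\cH_g$.
\item $\cH_f$ and $\cH_g$ have a common nonzero quotient.
\end{enumerate}
If $f$ and $g$ are general and these conditions hold, then exactly one affine automorphism $\varphi$ satisfies $f=g\circ\varphi$.
\end{theorem}

\begin{remark}
The critical values cannot be forgotten. General polynomials of degree $d$ form a connected family, so they all have the same intersection matrix for suitable geometric bases. Once the critical values are kept, the test used in \cite{Es}, simultaneous conjugacy of the local monodromies, separates any two inequivalent polynomials which satisfy Hypothesis~\ref{h:poly}. This applies in particular to Galois conjugate ones.
\end{remark}

\subsection{Torelli theorem for Lefschetz pencils.}
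For $X\subset\PP^r$ as in Section~\ref{ss:pencils} we consider the following conditions on the degree $d$.

\begin{hypothesis}\label{h:pencil}\hfill
\begin{enumerate}[i.]
\item $d\ge n+2$.
\item $K^{-1}(d)$ is ample.
\item $h^0(K(d))>n(n+1)^2\,h^0(K^2(2))$.
\end{enumerate}
\end{hypothesis}

\begin{theorem}\label{t:pencil}
Let $f$ be a Lefschetz pencil on $X$ whose degree $d$ satisfies Hypothesis~\ref{h:pencil}. Let $X'\subset\PP^{r'}$ be any smooth connected projective variety of dimension $n$, and let $f'$ be a Lefschetz pencil of degree $d'\ge n+2$ on it. If $\cV_f\cong\cV_{f'}$ as complex local systems, then there is an isomorphism $\varphi:X\to X'$ with $f=f'\circ\varphi$.
\end{theorem}

\begin{proposition}\label{p:bound}
Hypothesis~\ref{h:pencil} holds if $d\ge\max(n+2,\,9\deg X)$. For $X=\PP^n$ it holds if $d\ge n+2$.
\end{proposition}
\begin{proof}
For $\PP^n$ the bundle $K^2(2)$ has no sections. In general, let $e:=\deg X$. By Mumford's theorem on double point divisors \cite[Technical Appendix]{BM}, $K^{-1}(e-n-2)$ is globally generated. This gives (ii), and also $h^0(K^2(2))\le h^0(\cO_X(2e-2n-2))$. If $e\le n$ this number is zero and (iii) holds.

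Let $e>n$. Induction on hyperplane sections gives $h^0(\cO_X(m))\le e\binom{m+n}{n}$ for $m\ge0$. The direct image of $K(n+1)$ under a finite linear projection onto $\PP^n$ is $0$-regular of rank $e$, so it contains $\cO^{\oplus e}$. Therefore
$$h^0(K^2(2))\le e\binom{2e-n-2}{n},\qquad h^0(K(d))\ge e\binom{d-1}{n}.$$
Since $d-1\ge\frac92(2e-n-2)$, the second binomial coefficient is at least $(9/2)^n$ times the first. Finally $(9/2)^n>n(n+1)^2$ for $n\ge2$.
\end{proof}

\begin{example}
Some condition on $d'$ is necessary. Let $X$ be a surface, let $d\geq2$, and let $X'$ be the blow-up of $X$ at one base point of $f$, with exceptional curve $E$. The bundle $\cO(d)\otimes\cO(-E)$ is very ample. In the embedding which it defines, the strict transforms of the curves $X_t$ form a Lefschetz pencil of degree $d'=1$. It has the same local system as $f$, although $X'$ is not homeomorphic to $X$.
\end{example}

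We do not know whether conditions (ii) and (iii) can be removed from Hypothesis~\ref{h:pencil}.

\section{Volumes and point counts of polynomials}\label{s:appl}

\subsection{Real polynomials.}
Let $p$ be a nondegenerate local minimum of a real polynomial $f$. For small $t>0$, let $V_{f,p}(t)$ be the volume of the connected component of $\{f\le f(p)+t\}$ which contains $p$.

\begin{theorem}\label{t:volume}
Let $f,g\in\R[x_1,\dots,x_n]$ be general, with local minima $p$ and $q$. If $V_{f,p}(t)=V_{g,q}(t)$ for all small $t>0$, then $f-f(p)=g\circ\varphi-g(q)$ for a real affine map $\varphi$ of determinant $\pm1$ with $\varphi(p)=q$.
\end{theorem}
\begin{proof}
We may assume $f(p)=g(q)=0$. The boundary of the component is the vanishing cycle $\delta$ of $p$, and $V_{f,p}'(t)=I_{dx}(\delta,t)$. The map $\gamma\mapsto I_{dx}(\gamma,\cdot)$ is a morphism from $\cH_f$ to the sheaf of holomorphic functions. By Proposition~\ref{p:irr}, $\delta$ generates $\cH_f$. So the image is the nonzero local system spanned by the analytic continuations of $V'_{f,p}$. For the same reason this local system is a quotient of $\cH_g$.

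By Theorem~\ref{t:poly}, $f=g\circ\varphi$ for a unique complex affine automorphism $\varphi$. By uniqueness, $\varphi$ equals its complex conjugate. It sends $p$ to the only critical point of $g$ with value $0$, which is $q$. Finally $V_{g,q}=|\det\varphi|\,V_{f,p}$, so $|\det\varphi|=1$.
\end{proof}

\subsection{Polynomials over finite fields.}
For $f\in\F_q[x_1,\dots,x_n]$ and $t\in\F_q$, let $N_f(t)$ be the number of solutions of $f(x)=t$ in $\F_q^n$.

\begin{theorem}\label{t:count}
For all $n\ge2$ and $d\ge3$ there is a number $p_0$ with the following property. Let $\F_q$ have characteristic greater than $p_0$, and let $f,g\in\F_q[x_1,\dots,x_n]$ be general of degree $d$. If $N_f(t)=N_g(t)$ for all $t\in\F_q$, then $f=g\circ\varphi$ for an affine automorphism $\varphi$ defined over $\F_q$.
\end{theorem}
\begin{proof}
General polynomials of degree $d$ form an open subscheme $S$ of an affine space over $\Z[1/2d]$. If $t$ is a regular value of $f\in S$, the projective closure of $f^{-1}(t)$ is smooth. Let $\cP_f$ be the sheaf of its primitive middle cohomology with coefficients in $\Q_2$. It is lisse, nonzero, pure of weight $n-1$, and has a perfect pairing with values in $\Q_2(1-n)$.

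Over $\C$, the homology of the affine fiber maps onto the primitive homology of its closure, on which the intersection form is nondegenerate. So the complex local system which corresponds to $\cP_f$ is $\overline\cH_f$. By Proposition~\ref{p:irr} and Theorem~\ref{t:poly}, every complex point $(f,g)$ of $S\times S$ has this property:
\begin{enumerate}
\item[$(*)$] the number of affine automorphisms $\varphi$ with $f=g\circ\varphi$ is $0$ or $1$, and it is equal to $\dim\Hom(\cP_f,\cP_g)$.
\end{enumerate}
Let $U$ be the curve of common regular values of $f$ and $g$. At geometric points of $S\times S$, the groups $H^k_c(U,\cP_f\otimes\cP_g)$ are the stalks of constructible sheaves. So their dimensions are bounded constructible functions, and for $k=2$ the dimension is $\dim\Hom(\cP_f,\cP_g)$ by duality. Together with Chevalley's theorem, this shows that the locus where $(*)$ fails is constructible. It has no complex point, so it lies over finitely many primes. We take $p_0$ larger than these.

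Suppose that $f$ and $g$ are not affinely equivalent over $\overline\F_q$. Let $a_f(t)$ be the trace of Frobenius on the stalk of $\cP_f$ at $t\in U(\F_q)$. Counting the points of the projective fiber and of its part at infinity gives, by \cite{W1},
$$N_f(t)=q^{n-1}+(-1)^{n-1}a_f(t)+O(q^{(n-2)/2}).$$
Here and below the constants depend only on $n$ and $d$. The hypothesis thus gives
$$\sum_{t\in U(\F_q)}(a_f(t)-a_g(t))^2=O(q^{n-1}).$$
On the other hand, by $(*)$ the group $H^2_c$ is zero for $\cP_f\otimes\cP_g$. For $\cP_f\otimes\cP_f$ and $\cP_g\otimes\cP_g$ it has dimension one, and the pairing identifies it with $\Q_2(-n)$. The groups $H^0_c$ vanish, and the groups $H^1_c$ have weights at most $2n-1$ by \cite[Th\'eor\`eme 3.3.1]{W2}. By the trace formula the sum is $2q^n+O(q^{n-1/2})$. This is a contradiction if $p_0$ is large.

So $f=g\circ\varphi$ over $\overline\F_q$. By $(*)$ the map $\varphi$ is unique, hence defined over $\F_q$.
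\end{proof}

\section{Proof of Theorems~\ref{t:poly} and~\ref{t:pencil}}\label{s:proof}

\subsection{The periods of a polynomial.}
Let $f$ satisfy Hypothesis~\ref{h:poly}. By a \emph{section} we mean a holomorphic section $I$ of $\cH_f^*\otimes\cO$ on $\C\setminus\Sigma_f$. We write $I(\gamma,t)$ for its value on a flat family $\gamma$.

\begin{definition}\label{d:regular}
A section $I$ is \emph{regular of order $\alpha$} if, for all $\gamma$ and all $i$:
\begin{enumerate}[(a)]
\item $I(\gamma,t)=O\bigl(\bigl|\log|t-t_i|\bigr|\bigr)$ and $I(\delta_i,t)=O(|t-t_i|^{n/2-1})$ as $t\to t_i$.
\item $I(\gamma,t)=O(|t|^{\alpha-1})$ as $t\to\infty$.
\end{enumerate}
\end{definition}

This notion depends only on the local system and the lines $\C\delta_i$. The next proposition is a form of the known description of the Brieskorn lattice and its filtration (see C.~Sabbah~\cite{Sa}). We prove it with A.~Varchenko's determinant of periods~\cite{Va} and Cramer's rule, as L.~Gavrilov~\cite{Ga} does for Abelian integrals.

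\begin{proposition}\label{p:periods}
The regular sections of order $\alpha$ are exactly the sections $I_\omega$, where $\omega$ is a polynomial $n$-form of weight at most $\alpha$.
\end{proposition}
\begin{proof}
For large $|t|$, the substitution $x_k=t^{w_k}\xi_k$ identifies $f^{-1}(t)$ with a hypersurface $f_0(\xi)+R_t(\xi)=1$, where the coefficients of $R_t$ tend to zero. Take compact cycles $\gamma_1,\dots,\gamma_\mu$ which form a basis of $H_{n-1}(f_0^{-1}(1))$. They deform to flat families $\gamma_l(t)$ in $f^{-1}(t)$. If $\wt\omega\le\alpha$ and $\omega^{(\alpha)}$ is the part of weight $\alpha$, then
\begin{equation}\label{e:infty}
I_\omega(\gamma_l,t)=t^{\alpha-1}\Bigl(\int_{\gamma_l}\omega^{(\alpha)}/df_0+o(1)\Bigr).
\end{equation}
Put $\omega_j:=x^{a_j}dx$, with $x^{a_j}$ as in the proof of Lemma~\ref{l:basis}, and $\alpha_j:=\wt\omega_j$. By Brieskorn's theorem the forms $\omega_j/df_0$ are a basis of $H^{n-1}(f_0^{-1}(1))$, see \cite{Bri,AGV}. Moreover $\sum\alpha_j=n\mu/2$, by the symmetry of
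$$\sum_j u^{\alpha_j}=\prod_k\frac{u^{w_k}-u}{1-u^{w_k}} .$$
Hence $\Delta(t):=\det\bigl(I_{\omega_j}(\gamma_l,t)\bigr)$ is asymptotic to a nonzero multiple of $t^{\mu(n/2-1)}$. In particular the $\gamma_l(t)$ form a basis of $\cH_f$. By \eqref{e:infty}, \eqref{e:lead} and Lemma~\ref{l:log}, $I_\omega$ is regular of order $\alpha$ whenever $\wt\omega\le\alpha$.

The determinant of any $\mu$ regular sections in a flat basis is multiplied by $(-1)^n$ around $t_i$. Using a basis which contains $\delta_i$, we see that near $t_i$ it is
\begin{equation}\label{e:det}
O\Bigl(|t-t_i|^{n/2-1}\,\bigl|\log|t-t_i|\bigr|^{\mu-1}\Bigr).
\end{equation}
So $\Delta(t)/\prod_i(t-t_i)^{n/2-1}$ is single valued, has removable singularities, and has a nonzero limit at infinity. It is therefore a nonzero constant.

Now let $I$ be regular of order $\alpha$. By Cramer's rule, $I=\sum_j r_j(t)I_{\omega_j}$ with $r_j=\Delta_j/\Delta$, where $\Delta_j$ is obtained from $\Delta$ by replacing $I_{\omega_j}$ with $I$. The functions $r_j$ are single valued and, by \eqref{e:det}, entire. At infinity $r_j=O(|t|^{\alpha-\alpha_j})$. So $r_j$ is a polynomial of degree at most $\alpha-\alpha_j$, and it is zero if $\alpha<\alpha_j$. Then $\omega:=\sum r_j(f)\,\omega_j$ has weight at most $\alpha$, and $I=I_\omega$.
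\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:irr}]
Join $i$ and $j$ by an edge if $\langle\delta_i,\delta_j\rangle\ne0$. Suppose that this graph is disconnected. By \eqref{e:PL}, $\cH_f$ is then the direct sum of two nonzero local systems, each spanned by some of the $\delta_i$. The section which equals $I_{dx}$ on the first and $0$ on the second is regular of order $|w|$. By Proposition~\ref{p:periods} it is $cI_{dx}$ for a constant $c$. By \eqref{e:lead}, $I_{dx}(\delta_i,\cdot)\neq0$ for all $i$. So $c=1$ and $c=0$, a contradiction.

The graph is thus connected. Since $\mu\ge2$, no $\delta_i$ lies in the radical. A local subsystem which is not in the radical contains some $\delta_i$ by \eqref{e:PL}. It then contains the neighbors of $\delta_i$, and so the whole basis.
\end{proof}

\subsection{Reconstruction of the polynomial.}
\begin{proof}[Proof of Theorem~\ref{t:poly}]
The implications $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$ are clear. Assume (4). Objects attached to $g$ carry a prime, and its variables are called $y_k$. We may assume that $f$ and $g$ have the form given in Lemma~\ref{l:split}, with parts $f_1$ and $g_1$ in $m$ and $m'$ variables.

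\emph{The local systems.} By Proposition~\ref{p:irr} there is an isomorphism $\overline\Phi:\overline\cH_f\to\overline\cH_g$. By the same proposition and \eqref{e:PL}, the image of $h_i-1$ on $\overline\cH_f$ is the nonzero line spanned by the class $\bar\delta_i$. Hence $\Sigma_f=\Sigma_g$ and, for a common geometric basis, $\overline\Phi(\bar\delta_i)=c_i\bar\delta_i'$ with $c_i\ne0$. Applying $\overline\Phi$ to $(h_i-1)\bar\delta_j$ we get
$$c_i\langle\delta_j,\delta_i\rangle=c_j\langle\delta'_j,\delta'_i\rangle .$$
These equalities say that $\delta_i\mapsto c_i\delta_i'$ defines an isomorphism $\Phi:\cH_f\to\cH_g$.

\emph{The critical points.} The isomorphism $\Phi$ preserves regular sections and their orders. By Proposition~\ref{p:periods}, for every polynomial $P'(y)$ there is a polynomial $P(x)$ with $I_{P\,dx}(\gamma,t)=I_{P'dy}(\Phi\gamma,t)$ and
$$\wt P+|w|\le\wt P'+|w'| .$$
Taking $\gamma=\delta_i$ and using \eqref{e:lead}, we find $P(p_i)=\kappa_iP'(p'_i)$, where the constants $\kappa_i\neq0$ do not depend on $P'$. For $P'=1$ this gives $P\neq0$, so $|w|\le|w'|$. By symmetry $|w|=|w'|$. Then this $P$ is constant, and all the $\kappa_i$ are equal. We conclude:
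\begin{enumerate}
\item[$(**)$] for every $P'$ there is a $P$ with $\wt P\le\wt P'$ and $P(p_i)=P'(p_i')$ for all $i$, and the same holds with $f$ and $g$ interchanged.
\end{enumerate}

\emph{The automorphism.} Apply $(**)$ to $y_1,\dots,y_{m'}$. We obtain polynomials $\varphi_k$ of weight at most $w_k'<1/2$, which therefore involve only $x_1,\dots,x_m$. They define a map $\varphi:\C^m\to\C^{m'}$ with $\varphi(p_i)=p_i'$. In the same way we obtain $\psi:\C^{m'}\to\C^m$ with $\wt\psi_k\le w_k$ and $\psi(p'_i)=p_i$. The polynomial $\psi_k\circ\varphi-x_k$ has weight less than $1/2$ and vanishes at every $p_i$. By Corollary~\ref{c:vanish}(a) it is zero. So $\psi\circ\varphi$ is the identity, and likewise $\varphi\circ\psi$. In particular $m=m'$.

The polynomial $g_1\circ\varphi-f_1$ has weight at most $1$. Both of its terms have a critical point at $p_i$, with value $t_i$. By Corollary~\ref{c:vanish}(b) it is zero. Extending $\varphi$ by the identity in the remaining variables gives (1).

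If $f$ and $g$ are general, then $m=n$ and no preliminary change of coordinates is needed. The degrees agree because $|w|=|w'|$, so $\varphi$ is affine. Any other affine automorphism with $f=g\circ\varphi$ also sends $p_i$ to $p'_i$, so it equals $\varphi$ by Corollary~\ref{c:vanish}(a).
\end{proof}

\subsection{The periods of a pencil.}
Let $f=s_1/s_0$ be a Lefschetz pencil of degree $d\geq n+2$ with $\infty\notin\Sigma_f$. Dividing by $s_0$, we identify $W=H^0(X,K(d))$ with the space of $n$-forms which have at most a simple pole along $X_\infty$. Let $\mathcal F\subset\cV_f\otimes\cO$ be the Hodge bundle $F^{n-1}$. Its fiber at $t$ consists of the holomorphic $(n-1)$-forms $\sigma$ on $X_t$ whose class lies in $\cV_f$. We put $\|\sigma\|^2:=\bigl|\int_{X_t}\sigma\wedge\bar\sigma\bigr|$.

\begin{lemma}\label{l:W}
The map $\omega\mapsto\sigma_\omega$, where $\sigma_\omega(t):=(\omega/df)|_{X_t}$, is an isomorphism from $W$ onto the space of holomorphic sections $\sigma$ of $\mathcal F$ on $\PP^1\setminus\Sigma_f$ such that $\sigma(\infty)=0$ and $\|\sigma\|^2$ is integrable near $\Sigma_f$. In particular $\cV_f\ne0$.
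\end{lemma}
\begin{proof}
Let $Y:=\{(x,t)\in X\times\PP^1\mid x\in X_t\}$. It is the blow-up of $X$ along the base locus. If $Y_\infty$ is its fiber over $\infty$, then $K_Y(Y_\infty)$ is the pull-back of $K(d)$. So pulling back forms identifies $W$ with $H^0(Y,K_Y(Y_\infty))$.

Let $\omega=\eta/s_0\in W$. Then $\sigma_\omega(t)=\Res_{X_t}\bigl(\eta/(s_1-ts_0)\bigr)$. This form is holomorphic on $X_t$. Being a residue, its class lies in the kernel of the Gysin map, which is the stalk of $\cV_f$. The formula also shows that $\sigma_\omega$ vanishes at $\infty$. On $Y$ we have $\omega=dt\wedge\sigma_\omega$. So the map is injective, and $\|\sigma_\omega\|^2$ is integrable near $\Sigma_f$ by Fubini's theorem.

Conversely, let $\sigma$ be a section as in the statement. Outside the singular fibers, $dt\wedge\sigma$ is an $n$-form on $Y$ which is holomorphic except for at most a simple pole along $Y_\infty$. It is square integrable near the singular fibers, so it extends holomorphically across them. Thus it belongs to $W$. Finally $W\ne0$ by Lemma~\ref{l:adjoint}(a).
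\end{proof}

\subsection{Reconstruction of the manifold.}
\begin{proof}[Proof of Theorem~\ref{t:pencil}]
Objects attached to $f'$ carry a prime. After composing $f$ and $f'$ with the same automorphism of $\PP^1$, we may assume that $\infty\notin\Sigma_f\cup\Sigma_{f'}$. By Lemma~\ref{l:W} and Section~\ref{ss:pencils}, both local systems are nonzero and irreducible, and have nontrivial monodromy around each of their critical values. So $\Sigma_f=\Sigma_{f'}$. We number the critical points so that $f(p_i)=f'(p_i')=t_i$.

\emph{The Hodge bundles.} This step is Deligne's argument \cite{De87}. The local system $\cV_f^*\otimes\cV_{f'}$ underlies a polarizable rational variation of Hodge structure of weight $0$. By the theorem of the fixed part \cite[Theorem 7.22]{Sc}, its flat global sections form a rational Hodge substructure of every stalk. By Schur's lemma this substructure has dimension one, so it has type $(0,0)$. Hence there is an isomorphism $\Phi:\cV_f\to\cV_{f'}$ which is defined over $\Q$ and maps $\mathcal F$ onto $\mathcal F'$. Again by Schur's lemma, $\Phi$ multiplies the intersection form by a nonzero constant. So it multiplies the norm by a constant. By Lemma~\ref{l:W} it induces an isomorphism $\Psi:W\to W'$ with $\sigma_{\Psi\omega}=\Phi\sigma_\omega$.

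\emph{The critical points.} The map $\Phi$ sends the image $\C\delta_i$ of $h_i-1$ to $\C\delta'_i$. Therefore $I_{\Psi\omega}(\delta_i',t)=c_iI_\omega(\delta_i,t)$ for constants $c_i\ne0$. The points $p_i$ and $p_i'$ do not lie on the members at infinity, so \eqref{e:lead} applies. It shows that $\omega(p_i)=0$ if and only if $(\Psi\omega)(p_i')=0$. We identify $W'$ with $W$ by means of $\Psi$. By Lemma~\ref{l:adjoint}(a), both $X$ and $X'$ are now embedded in $\PP(W^*)$, and $p_i=p_i'$ for all $i$. Thus
$$Z\subset X\cap X'.$$

\emph{The manifolds.} Let $A'$ and $B'$ be the spaces which Lemma~\ref{l:adjoint} attaches to $X'$ and $d'$. Put $\nu:=h^0(X,\cI_Z\otimes K^2(2d))$. By Lemma~\ref{l:adjoint}(a) for $X'$, Hypothesis~\ref{h:pencil}(iii) and Proposition~\ref{p:Z}(a),
\begin{equation}\label{e:count}
\dim B'\ge\frac{\dim W}{n+1}>n(n+1)\,h^0(X,K^2(2))\ge2\nu .
\end{equation}
Fix nonzero $a_1,a_2\in A'$. For $b\in B'$, the products $a_1b$ and $a_2b$, formed on $X'$, are elements of $W$. We regard them as sections of $K(d)$ on $X$. Then $u(b):=(a_1b,a_2b)$ is a vector in a two-dimensional space over the function field $\C(X)$, and it is nonzero if $b\ne0$. For $b,c\in B'$ consider the quadric
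$$Q(b,c):=(a_1b)\cdot(a_2c)-(a_2b)\cdot(a_1c)\in\operatorname{Sym}^2W .$$
It vanishes on $X'$, hence on $Z$. So its restriction to $X$, which is the determinant of $u(b)$ and $u(c)$, lies in a fixed space of dimension $\nu$. For each $b$, the subspace
$$B'_b:=\{c\in B'\mid Q(b,c)|_X=0\}$$
has therefore codimension at most $\nu$.

Let $b_1,b_2\in B'$. By \eqref{e:count} there is a nonzero $c\in B'_{b_1}\cap B'_{b_2}$. Both $u(b_1)$ and $u(b_2)$ are multiples of the nonzero vector $u(c)$ over $\C(X)$. Hence $Q(b_1,b_2)$ vanishes on $X$. This holds for all $a_1,a_2,b_1,b_2$. So at every point $[\lambda]$ of $X$ the form $\lambda(ab)$ on $A'\times B'$ has rank at most $1$. By Lemma~\ref{l:adjoint}(b), $X\subset X'$. Both varieties are irreducible of dimension $n$, so $X=X'$.

\emph{The pencils.} The hyperplane bundle of $\PP(W^*)$ restricts to $K(d)$ on $X$ and to $K'(d')$ on $X'$. So $\cO_{X'}(d')\cong\cO_X(d)$, and we may regard $s_0'$ and $s_1'$ as sections of $\cO_X(d)$. Near $p_i$ the functions $f$ and $f'$ are holomorphic, and both have a critical point there with value $t_i$. Hence the section
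$$s_0s_1'-s_1s_0'=s_0s_0'\,(f'-f)$$
of $\cO_X(2d)$ vanishes to order two at every point of $Z$. By Proposition~\ref{p:Z}(b) it is zero. Thus $f=f'$.
\end{proof}

\end{document}
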